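# A shape theorem for the collapsed interacting self-avoiding walk in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the interacting self-avoiding walk (ISAW) on the face-centred cubic lattice, with nearest-neighbour steps, a nearest-neighbour attraction of intensity $\beta$ and no directedness constraint. For every large $\beta$ we prove that the polymer of length $L$ collapses to a globule whose diameter is of order $L^{1/3}$. This globule is a truncated octahedron, up to a fraction of its volume that vanishes as $\beta\to\infty$. The partition function carries a surface factor $\exp\big(-(6\cdot2^{1/3}\beta+O(\sqrt\beta))L^{2/3}\big)$, which is absent for small $\beta>0$. The model therefore undergoes a collapse transition.

The proofs rest on a surgery that reconnects any number of strands in a fully packed region while creating only boundedly many vacancies.

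**Contents.** 1. Introduction and results. 2. Organization of the proof. 3. Preparations. 4. Proof of Theorems A and B(i) subject to Theorem D. 5. Proof of Theorem D. 6. Proof of Theorem B(ii).

## 1. Introduction and results

A long polymer in a poor solvent is expected to shrink to a droplet of positive density, held together by surface tension. This picture is now understood in detail for a partially directed walk in the plane, up to the critical shape theorem of Carmona and Pétrélis (2017). That model was introduced as a substitute for the ISAW. Here we prove collapse for the ISAW itself, in dimension three.

### 1.1. The model

The face-centred cubic lattice is $\mathbb L=\{x\in\mathbb Z^3: x_1+x_2+x_3\text{ even}\}$, each site being adjacent to its twelve nearest neighbours. Let $\Omega_L$ be the set of self-avoiding walks $w=(w_1,\dots,w_L)$ on $\mathbb L$ with $w_1=0$. For $\beta\ge0$ the Hamiltonian and the polymer law are
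$$H_L(w)=\sum_{i<j-1}\mathbf 1_{\{w_i\sim w_j\}},\qquad P_{L,\beta}(w)=\frac{e^{\beta H_L(w)}}{Z_{L,\beta}},\quad w\in\Omega_L .$$
We write $A(w)$ for the set of occupied sites. We let $N_L(w)$ be the number of lattice edges joining one of the first $\lfloor L/2\rfloor$ monomers to one of the others.

### 1.2. Main results: the size and shape of the globule

Consider the truncated octahedron
$$\mathcal T=\{x\in\mathbb R^3:\ |x|_\infty\le 2^{-1/3},\ |x|_1\le 3\cdot2^{-4/3}\}.$$
The set $\mathcal T_L=\mathbb L\cap L^{1/3}\mathcal T$ has $L(1+o(1))$ sites. Put $\tau=6\cdot2^{1/3}$.

**Theorem A (Shape theorem).** *There exist $\beta_0,C_0<\infty$ such that, for every $\beta\ge\beta_0$ and all large $L$,*
$$P_{L,\beta}\big(\operatorname{diam}A(w)>C_0L^{1/3}\big)\le e^{-\beta L^{1/3}/6}.\tag{1.1}$$
*Moreover, for every $\varepsilon>0$ there exists $\beta(\varepsilon)<\infty$ such that, for $\beta\ge\beta(\varepsilon)$,*
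$$\lim_{L\to\infty}P_{L,\beta}\Big(\min_{x\in\mathbb L}\big|A(w)\,\triangle\,(x+\mathcal T_L)\big|>\varepsilon L\Big)=0.\tag{1.2}$$

Any $L$ sites have diameter at least $cL^{1/3}$, so the size exponent equals $1/3$. In particular the sets $L^{-1/3}A(w)$ are tight for the Hausdorff distance.

**Theorem B (Collapse transition).** *There exist $0<\beta_1<\beta_0<\infty$ and $C<\infty$ such that $F(\beta)=\lim\frac1L\log Z_{L,\beta}$ exists in both cases below and, for all large $L$:*

*(i) If $\beta\ge\beta_0$, then*
$$\big|\log Z_{L,\beta}-F(\beta)L+\tau\beta L^{2/3}\big|\le C\sqrt\beta\,L^{2/3}.$$
*Furthermore $P_{L,\beta}(N_L\ge L^{2/3})\to1$.*

*(ii) If $0\le\beta\le\beta_1$, then*
$$\big|\log Z_{L,\beta}-F(\beta)L\big|\le C\sqrt L\log L.$$
*Furthermore $P_{L,\beta}(N_L\le C\sqrt L\log L)\to1$.*

Define $F$ for all $\beta$ as an upper limit, and define the surface free energy by
$$\sigma(\beta)=\limsup_{L\to\infty} L^{-2/3}\big(F(\beta)L-\log Z_{L,\beta}\big).$$
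It vanishes on $[0,\beta_1]$ and is positive for large $\beta$. Hence it is not real analytic, and $\beta_c=\inf\{\beta:\sigma(\beta)>0\}$ belongs to $(0,\infty)$.

Three difficulties have to be overcome.

1. The interior of the globule has positive entropy even at $\beta=\infty$, and it must form a single chain. There is no ground state around which to expand.
2. The surface energy is of order $\beta$ per unit area. Dense configurations must therefore be cut and glued, along arbitrary surfaces, at a cost $o(\beta)$ per unit area.
3. In dimension three a bound on the area does not control the diameter. It allows filaments of length $L^{2/3}$, possibly carrying smaller droplets.

Several questions are left open. We do not identify an exact limit shape at fixed $\beta$, we say nothing about $\beta\in(\beta_1,\beta_0)$, and we do not determine the size exponent for small $\beta$. The simple cubic lattice is not covered, for the reason given in Remark 3.4.

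### 1.3. Background: directed models and weak attraction

For the interacting partially directed walk, the collapsed shape was found by Carmona, Nguyen and Pétrélis (2016), and the extended and critical limits by Carmona and Pétrélis (2016, 2017). Pétrélis and Torri (2018) proved a collapse transition for the planar prudent walk and posed the corresponding problem for the ISAW. These works rely on a representation by one-dimensional random walks, which the ISAW lacks.

For the ISAW, the free energy of polygons exists at every $\beta$ (Tesi et al., 1996). Weak attraction was treated by Ueltschi (2002) for unbounded steps, and by Hammond and Helmuth (2019) for an attraction between parallel bonds. The survey of Carmona et al. (2018) records the existence of a transition as open. Condensation is also known for random walks penalized by the boundary of their range, which are not self-avoiding (Berestycki and Yadin, 2019; Biskup and Procaccia, 2018).

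A surface factor in the collapsed partition function was conjectured by Owczarek, Prellberg and Brak (1993). For the present model, simulations put the transition near $\beta=0.122$ (Vogel, Bachmann and Janke, 2007). We know of no earlier proof of collapse for a three-dimensional ISAW.

## 2. Organization of the proof

This section states the two tools on which the proof rests, Theorems C and D, and then three propositions that lead from them to Theorem A. The letters $c,C$ denote positive absolute constants, which may change from line to line, while $C_\beta$ may depend on $\beta$. We enlarge $\beta_0$ whenever needed.

### 2.1. Perimeter representation

Distances are graph distances, and $B_r(S)$ is the $r$-neighbourhood of $S$. For a finite set $X$:

- $\partial X$ is the set of sites of $X$ having a neighbour outside $X$;
- $\operatorname{Per}(X)$ is half the number of edges leaving $X$;
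- $\operatorname{hull}(X)$ is the complement of the infinite component of $X^c$.

The perimeter is subadditive, and
$$\tfrac12|\partial X|\le\operatorname{Per}(X)\le6|\partial X|,\qquad|\operatorname{Per}(X)-\operatorname{Per}(Y)|\le6|X\triangle Y|.$$
A *solid* is a finite nonempty connected set with connected complement. An edge is *in* $X$ if both its extremities are.

A *forest* is a finite set $\omega$ of edges with no cycle and with all degrees at most $2$. Its *ends* are its sites of degree $1$. A *polygon* is a single cycle. In both cases $A(\omega)$ denotes the set of sites of positive degree, and the other sites are *vacant*.

Counting edges gives $H_L(w)=5L+1-\operatorname{Per}(A(w))$. Given a real number $f$, to be chosen later, we give walks, forests and polygons the weight
$$W(\omega)=\exp\big(-f|A(\omega)|-\beta\operatorname{Per}(A(\omega))\big).$$
Then $P_{L,\beta}=W/\tilde Z_L$, where
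$$\tilde Z_L=\sum_{w\in\Omega_L}W(w)=e^{-(5\beta+f)L-\beta}Z_{L,\beta}.$$
We let $q_m$ be the total weight of the polygons with $m$ sites, counted modulo translations.

### 2.2. Surgery

A forest may be given *virtual edges*. They join arbitrary pairs of sites, and they count towards degrees and cycles.

**Theorem C (Surgery).** *There exists $R\ge7$ with the following property. Let $\omega$ be a forest, let $S$ be a finite connected set such that all ends of $\omega$ lie in $B_1(S)$, and let $s\in S$. Then there is a polygon $\gamma$ such that*

*(a) $\gamma$ and $\omega$ differ only by edges in $B_6(S)\cup B_R(s)$;*

*(b) outside $B_R(s)$, the set $A(\gamma)$ coincides with $A(\omega)\cup B_5(S)$.*

*The forest may contain virtual edges whose extremities lie outside $B_6(S)\cup B_R(s)$.*

We call this the surgery along $S$ with root $s$. All arbitrary choices are made by a fixed rule. The surgery changes $A$ at no more than $C|S|$ sites, and for given $(S,s)$ it is at most $C^{|S|}$-to-one. The essential point is that it creates vacancies only near the root.

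### 2.3. The dense phase in an arbitrary domain

For a solid $X$, let $\mathcal F(X)$ be the set of forests $\omega$ with edges in $X$ such that:

- every site of $X\setminus\partial X$ has degree $0$ or $2$;
- the set $D=D(\omega)$ of vacant sites of $X\setminus\partial X$, called *holes*, is disjoint from $B_{20}(\partial X)$.

Set
$$Q(X)=\sum_{\omega\in\mathcal F(X)}e^{-f|X\setminus D|-\beta\operatorname{Per}(D)},$$
and let $\mathbf P_X$ be the corresponding probability measure.

**Theorem D.** *There exists $K<\infty$ such that for every $\beta\ge\beta_0$ one can choose $f\in[0,9]$ so that, for every solid $X$,*
$$-K|\partial X|\le\log Q(X)\le K\sqrt\beta\,|\partial X|\qquad\text{and}\qquad\mathbf E_X|D|\le K|X|/\beta .$$

### 2.4. Outline of the proof of Theorem A

Take $\beta\ge\beta_0$ and $f$ as in Theorem D. A *framed forest* is a pair $(\omega,S)$, where $\omega$ is a nonempty forest and $S$ is a finite connected set, such that the ends of $\omega$ lie in $B_1(S)$ and $A(\omega)\subset\operatorname{hull}(S)$. The first proposition is a Peierls estimate.

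**Proposition 2.1.** *With each framed forest one can associate a finite set $E\supset A(\omega)$ such that $S\cap\partial A(\omega)\subset\partial E$ and*
$$\sum_{(\omega,S)}W(\omega)\exp\Big((\beta-C\sqrt\beta)\operatorname{Per}(E)-C\sqrt\beta\,|S\setminus\partial A(\omega)|\Big)\le1,$$
*the sum being taken modulo translations.*

The second assembles a walk from given polygons and from spare monomers.

**Proposition 2.2.** *There is an absolute constant $C_1$ such that, if $L\ge2$, $k\ge0$ and $m=L-\sum_{i=1}^km_i\ge C_1k$, then*
$$\tilde Z_L\ge\exp\Big(-(\tau\beta+C\sqrt\beta)m^{2/3}-C_\beta(k+\log L)\log L\Big)\prod_{i=1}^kq_{m_i}.$$

These two propositions give (1.2) and Theorem B(i). For (1.1) we also need a deterministic statement: a solid of large diameter has a thin part that can be cut off cheaply. Boxes are defined in Section 3.1.

**Proposition 2.3.** *For all $\eta\in(0,1)$ and $M\ge1$ there exists $C_2$ such that the following holds for large $\ell$. Let $G$ be a solid with $|\partial G|\le M\ell^2$ and $\operatorname{diam}G>C_2\ell$, and let $v,v'\in G$. Then there exist*

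- *disjoint, non-adjacent boxes $\Delta_1,\dots,\Delta_k$ with $k\le C_2\log\ell$, each meeting $\partial G$, whose union $\mathcal K$ contains $v$ and $v'$;*
- *connected sets $S_i\subset\Delta_i$ containing $G\cap\partial\Delta_i$ and $\{v,v'\}\cap\Delta_i$,*

*such that $p=|\partial G\setminus\mathcal K|$ satisfies*
$$p\ge\ell,\qquad|G\setminus\mathcal K|^{2/3}\le\eta p,\qquad\sum_i|S_i|\le\eta p.\tag{2.1}$$

**Remark 2.4.** Several ideas are borrowed. Defining $f$ through an ensemble forced to be dense is in the spirit of the truncated models of Zahradník (1984). The upper bound in Theorem D uses the dead leaves tessellation of Matheron (1968). The growing and merging boxes behind Proposition 2.3 come from the ball construction of Sandier (1998) and Jerrard (1999). Theorem B(ii) adapts the "repulsion on average" argument of Hammond and Helmuth (2019) and the decomposition of Hammersley and Welsh (1962).

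## 3. Preparations

Section 3.1 collects standard facts. Section 3.2 shows how ends and vacancies can be moved through a forest, and Section 3.3 deduces Theorem C.

### 3.1. Geometry and entropy

The map
$$x\mapsto y=\tfrac12(x_1+x_2+x_3,\ x_1-x_2-x_3,\ x_2-x_1-x_3,\ x_3-x_1-x_2)$$
identifies $\mathbb L$ with $\{y\in\mathbb Z^4:\sum y_i=0\}$, the steps being the vectors $e_i-e_j$. In the coordinates $(y_1,y_2,y_3)$ the lattice is $\mathbb Z^3$. It contains all the usual edges of $\mathbb Z^3$, and a step changes each coordinate by at most $1$. Cubes refer to these coordinates. A *box* of radius $r\ge1$ is the set of sites of a cube $z+[-r,r]^3$ with $z\in\mathbb R^3$.

**Lemma 3.1.**

*(a) If $X$ is a solid, then $\partial X$ is connected.*

*(b) Every finite $X$ satisfies $|X|\le C|\partial X|^{3/2}$. If $X$ occupies at most half of a cubic cell $\Lambda$ of side $r$, then $|X\cap\Lambda|\le Cr|\partial X\cap\Lambda|$.*

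*(c) At most $C^k$ connected sets of size $k$ contain a given site.*

*(d) Any $p$ sites of a box of radius $r$ lie in a connected subset of the box of size at most $Cr(p+1)^{2/3}$. If they lie on its boundary, the size can be taken at most $Cr(p+1)^{1/2}$.*

*Proof.* For (a) we follow Timár (2013). The lattice is the $1$-skeleton of a tiling of space by tetrahedra and octahedra, so triangles generate its cycles modulo $2$. Suppose that $\partial X$ splits into two non-adjacent parts, and let $\Pi$ be the set of edges leaving $X$ from the first part. Every triangle, hence every cycle, has an even number of edges in $\Pi$. But $X$ and $X^c$ are connected, so some cycle has exactly one.

Statements (b) and (c) are classical, (b) being inherited from $\mathbb Z^3$. For (d), which goes back to Few (1955), join each site to a grid of lines of mesh $\lceil r(p+1)^{-1/3}\rceil$ in the box, or of mesh $\lceil r(p+1)^{-1/2}\rceil$ on its faces. $\square$

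The zonotope generated by the twelve steps is $\{|x|_\infty\le4,\ |x|_1\le6\}$. It is a dilate of $\mathcal T$, and its volume is $128$ times the volume per site. Since $3\cdot128^{1/3}=2\tau$, the edge-isoperimetric theorem of Barber and Erde (2018) reads
$$\min_{|E|=n}\operatorname{Per}(E)=(\tau+o(1))\,n^{2/3}.\tag{3.1}$$
Its stable version (Barber et al., 2023, Theorem 1.2) states that for every $\varepsilon>0$ there is $\varepsilon'>0$ such that, for $|E|=n$ large,
$$\operatorname{Per}(E)\le(\tau+\varepsilon')n^{2/3}\quad\Longrightarrow\quad\min_x|E\triangle(x+\mathcal T_n)|\le\varepsilon n.\tag{3.2}$$

We write $\operatorname{Ent}$ for Shannon entropy. The Gibbs inequality says that $\operatorname{Ent}(\xi)-\mathbf E\,U(\xi)\le\log\sum e^{-U}$, with equality for the Gibbs law. Shearer's inequality (Chung et al., 1986) says that
$$\sum_I\alpha_I\operatorname{Ent}\big((\xi_i)_{i\in I}\big)\ge\lambda\operatorname{Ent}(\xi)$$
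whenever $\alpha_I\ge0$ and $\sum_{I\ni i}\alpha_I\ge\lambda$ for every index $i$.

### 3.2. Sweeping the defects

Let $B_n=B_n(0)$ and $\mathbb S_n=B_n\setminus B_{n-1}$. The distance from $y$ to $0$ is the sum of the positive coordinates among $y_1,\dots,y_4$, so $B_n$ is a cuboctahedron. We classify the sites of $\mathbb S_n$ by their numbers of positive and negative coordinates:

- $(1,1)$: *corners*;
- $(1,2)$ or $(2,1)$: *ridge sites*;
- $(1,3)$ or $(3,1)$: *triangle sites*;
- $(2,2)$: *square sites*.

A corner and its four neighbours in $\mathbb S_n$, which are ridge sites, are called *special*.

The neighbours of $y\in\mathbb S_n$ in $\mathbb S_{n-1}$, its *targets*, are the sites $y-e_i+e_j$ with $y_i>0>y_j$. Thus:

- A corner has one target, which is a corner.
- Number a ridge of $\mathbb S_n$ from $0$ to $n$, its two corners included. For $0<k<n$, site $k$ has targets $k-1$ and $k$ on the corresponding ridge of $\mathbb S_{n-1}$.
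- A triangle site has three targets, none of them a corner.
- A closed square face is a copy of $\{0,\dots,n\}^2\subset\mathbb Z^2$. The square site $(a,b)$ has the four targets $\{a-1,a\}\times\{b-1,b\}$.

Let $n\ge5$. If a square site has a corner among its targets, we forbid that corner. Otherwise it has at most one special target, which we forbid. Every triangle or square site then keeps at least three *admissible* targets, none of them a corner.

Conversely, the neighbours of $v\in\mathbb S_{n-1}$ in $\mathbb S_n$ are the sites $v+e_i-e_j$ with $i\ne j$ and $v_i\ge0\ge v_j$. Two of them are adjacent if they share $i$ or $j$. This gives the following property.

**(∗)** If $v$ is not a corner, its neighbours in $\mathbb S_n$ are covered by two cliques. If $v$ is a triangle site, they form one clique.

Given $d:\mathbb S_n\to\{0,1,2\}$, the *demand* of $u\in\mathbb S_n$ is $d(u)-\deg_\omega(u)$. A forest $\omega$ is *ready for $(n,d)$* if:

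- its only edges meeting $B_{n-1}$ join special sites of $\mathbb S_n$ to corners of $\mathbb S_{n-1}$;
- all demands are nonnegative, those of corners are $0$, and those of the other special sites are at most $1$.

**Lemma 3.2.** *Let $n\ge5$ and let $\omega$ be ready for $(n,d)$.*

*(a) By adding edges in $\mathbb S_n$ or between $\mathbb S_n$ and $\mathbb S_{n-1}$, one can extend $\omega$ to a forest with degree $d$ on $\mathbb S_n$.*

*(b) By adding edges in $B_n$, one can extend $\omega$ to a forest with degree $d$ on $\mathbb S_n$ that is ready for $(n-1,2)$.*

*Proof.* (a) As long as two adjacent sites of $\mathbb S_n$ have positive demand and lie in different components, join them. Here a vacant site counts as a component. When this stops, two adjacent sites with positive demand are the two ends of one path. The sites with positive demand therefore split into mutually non-adjacent *clusters*. Each cluster is either a single site, or two adjacent sites of demand $1$.

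We now serve the demands by edges to non-corner targets, never using the same target twice for one cluster. By (∗), such a target is adjacent to at most two clusters, so its degree will not exceed $2$. A triangle target will have degree at most $1$.

Serve the ridge sites first. Ridge sites of different clusters have no common non-corner target. A cluster with two units of demand on one ridge has two non-corner targets available, because $n\ge5$ and special sites have demand at most $1$. All these edges go to vacant sites, so they create no cycle.

Then serve the remaining demands one unit at a time. Let $u$ be the current site. At least two of its admissible targets have not been used by its cluster, and they have degree at most $1$. The component of $u$ contains at most one other site of degree at most $1$. So one of the two targets lies in another component, and we join $u$ to it.

(b) Start from the forest just built. Suppose that a corner $o$ of $\mathbb S_{n-1}$ is vacant, and pick a neighbour $v$ of $o$ in $\mathbb S_{n-1}$. The neighbours of $v$ in $\mathbb S_n$ consist of a clique of three sites and of two square sites. Among the latter, $v$ is admissible only for the site $u$ adjacent to $o$. If the edge $uv$ was added, replace it by $uo$. Otherwise $\deg v\le1$, and we add $vo$. Now no corner is vacant.

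The other special sites of $\mathbb S_{n-1}$ come in adjacent pairs, one pair at each angle of each triangular face. Each pair has a common neighbouring triangle site, of degree at most $1$, and these triangle sites are distinct. If both sites of a pair are vacant, join them. If only one is, join it to that triangle site. Finally, join each corner of degree $1$ to its target in $\mathbb S_{n-2}$.

Each of these new edges has a previously vacant extremity, so no cycle appears. $\square$

**Lemma 3.3.** *Let $\omega$ be a forest, $S$ a finite connected set and $s\in S$. There is a forest that differs from $\omega$ only by edges in $B_6(S)$, has the same degrees as $\omega$ outside $B_5(S)$, and has degree $2$ on $B_5(S)\setminus B_4(s)$.*

*Proof.* First take $S=\{0\}$, and let $d=\deg_\omega$ on $\mathbb S_6$. Delete all edges meeting $B_5$, except those from special sites of $\mathbb S_6$ to corners of $\mathbb S_5$. A corner of $\mathbb S_6$ loses no edge and another special site loses at most one, so the result is ready for $(6,d)$. Apply Lemma 3.2(b) with $n=6$, and then Lemma 3.2(a) with $n=5$. We call this operation a *sweep* at $0$.

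In general, order $S$ as $x_1,\dots,x_m=s$ so that each $x_i$ with $i<m$ has a later neighbour. Sweep at these sites in turn. Given $y\in B_5(S)\setminus B_4(s)$, take the last $i$ such that $y\in B_5(x_i)$. Then $y\notin B_4(x_i)$, for otherwise $i<m$ and $y$ would be within distance $5$ of a later neighbour of $x_i$. So the $i$-th sweep gives $y$ degree $2$, and the later sweeps preserve this degree. $\square$

**Remark 3.4.** On a bipartite lattice, the degrees of a forest have the same sum over the two colour classes. Ends and vacancies thus carry a conserved charge, and Lemma 3.3 fails. This is why we work on $\mathbb L$.

### 3.3. Proof of Theorem C

Let $n_1$ be a large absolute constant, let $R=n_1+6$, and take $s=0$. Apply Lemma 3.3 to $S\cup B_{n_1}$. All ends now lie in $B_4$. Delete the edges meeting $B_{n_1-1}$, except those from special sites of $\mathbb S_{n_1}$ to corners of $\mathbb S_{n_1-1}$, and apply Lemma 3.2(a) with $d\equiv2$. All ends now lie on $\mathbb S_{n_1-1}$, and $B_{n_1-2}$ is vacant.

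Suppose that the forest has $k$ ends, all on $\mathbb S_n$ with $n\ge5$, and that $B_{n-1}$ is vacant. Join every corner that is an end to its target. Apply Lemma 3.2(a), with $d=2$ on occupied sites and $d=0$ on vacant ones. If $\mathbb S_{n-1}$ now carries $k_1$ sites of degree $1$ and $k_2$ sites of degree $2$, then $k_1+2k_2\le k$.

Assume that $m=k_1+k_2\ge3$. From a rooted spanning tree of $\mathbb S_{n-1}$, repeatedly cut off a minimal subtree of descendants with at least three occupied sites. Each such piece has at most $25$ occupied sites, so we get at least $m/75$ disjoint connected pieces.

Treat in turn the pieces with no site of degree $2$. Say that two ends are linked if a path of the piece with vacant interior joins them. This defines a connected graph on at least three ends, so some end is linked to two others. One of those two is not in its component of the forest, and we add the corresponding path.

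Each piece thus accounts for the loss of two ends, either through a site of degree $2$ or through an added path. The new number of ends $k'$ satisfies $k'\le m$ and $k'\le k-2m/75$. In all cases,
$$k'\le\max\big(2,\tfrac{75}{77}k\big).$$

Initially $k\le Cn_1^2$. If $n_1$ is large, then after $C\log n_1<n_1-10$ repetitions at most two ends remain. The forest is nonempty, so it is a single path. We close it through the vacant inner ball.

Outside the modified region we have used only the abstract graph structure of the forest, so virtual edges are allowed. $\square$

## 4. Proof of Theorems A and B(i) subject to Theorem D

### 4.1. The Peierls estimate, i.e., proof of Proposition 2.1

Write $A=A(\omega)$, and let $\Gamma$ be the component of $B_{21}(S\cup\partial A)$ containing $S$. The infinite component of $\Gamma^c$ does not meet $A$.

Let $X$ be a finite component of $\Gamma^c$. It is a solid, because $\Gamma$ is connected. The sites of $\partial X$ are adjacent to $\Gamma$ but not in it, so $B_{21}(\partial X)$ does not meet $\partial A$. Being connected, $B_{21}(\partial X)$ is either disjoint from $A$ or contained in $A$.

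In the first case $X\cap A=\emptyset$, since $X$ contains no end and $\omega$ has no cycle. In the second case we call $X$ *full*. The restriction of $\omega$ to $X$ then belongs to $\mathcal F(X)$, with set of holes $D_X=X\setminus A$.

Let $E$ be the union of $A$ and of the full components. Then
$$\operatorname{Per}(A)=\operatorname{Per}(E)+\sum_{X\text{ full}}\operatorname{Per}(D_X),\qquad\partial A\cap\Gamma\subset\partial E.$$
In particular $S\cap\partial A\subset\partial E$, and
$$|\Gamma|\le C\big(\operatorname{Per}(E)+|S\setminus\partial A|\big).\tag{4.1}$$

Fix $\Gamma$. There are at most $C^{|\Gamma|}$ choices for $S$, for the edges of $\omega$ meeting $\Gamma$ and for the list of full components. Also $\sum_X|\partial X|\le12|\Gamma|$ and $f\ge0$. By Theorem D, the sum of $W(\omega)e^{\beta\operatorname{Per}(E)}$ over the framed forests with this $\Gamma$ is at most $e^{C\sqrt\beta|\Gamma|}$. We conclude with (4.1) and Lemma 3.1(c), taking the constant in the proposition large enough. $\square$

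### 4.2. Assembling a walk, i.e., proof of Proposition 2.2

**Step 1: concatenation.** Given two polygons, let $v$ be a site of the first that maximizes $y_1$. Translate the second so that one of its sites minimizing $y_1$ is at $v+(1,0,0)$. Delete an edge at each of these two sites, and perform the surgery along $B_2(v)$. The total number of sites changes by at most a constant $C_1$, and the total perimeter increases by at most $C$. On polygons of size at most $L$ modulo translations, this map is at most $CL$-to-one.

Join $k\ge1$ polygons in this way. Then delete an edge at a site maximizing $y_1$, and attach there a straight tail that brings the length to exactly $L$. For $m=L-\sum m_i\ge C_1k$ this gives
$$\tilde Z_L\ge L^{-Ck}e^{-C\beta m}\prod_{i=1}^kq_{m_i}.\tag{4.2}$$

**Step 2: one droplet.** For a large integer $r$, consider the solid $X=\{x\in\mathbb L:|x|_\infty\le4r,\ |x|_1\le6r\}$. Up to $O(r)$ sites, $B_5(X)$ is the set of sites of the polytope $\{|x|_\infty\le4r+5,\ |x|_1\le6r+10\}$. Counting the lattice lines that meet it in each of the six directions gives
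$$\operatorname{Per}(B_5(X))=192r^2+O(r)=\tau|X|^{2/3}+O(r).$$

By Theorem D and Markov's inequality, the forests of $\mathcal F(X)$ with $|D|\le2K|X|/\beta$ contribute at least $\frac12e^{-K|\partial X|}$ to $Q(X)$. The surgery along $\partial X$ turns such a forest into a polygon occupying $B_5(X)\setminus D$, up to $C$ sites. This map is at most $C^{|\partial X|}$-to-one modulo translations.

Choose $r$ in terms of $n$ and keep the best size of polygon. We obtain that for every $n\ge n(\beta)$ there is $m'$ with
$$(1-C/\beta)n\le m'\le n-C_1,\qquad q_{m'}\ge e^{-(\tau\beta+C)n^{2/3}}.\tag{4.3}$$

**Step 3: conclusion.** Start from $n_0=m-C_1k$. As long as $n_j\ge n(\beta)$, choose $m'_j$ by (4.3) with $n=n_j$, and set $n_{j+1}=n_j-m'_j-C_1\le Cn_j/\beta$. There are at most $C\log L$ steps, and
$$\sum_jn_j^{2/3}\le(1+C\beta^{-2/3})\,m^{2/3}.$$
Apply (4.2) to all the sizes $m_i$ and $m'_j$. At most $C_\beta(k+\log L)$ monomers are left over, which gives the result. If there is no polygon at all, then $L<n(\beta)$ and it suffices to enlarge $C_\beta$. $\square$

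### 4.3. Surface term and shape, i.e., proof of Theorem B(i) and of (1.2)

Let $w\in\Omega_L$ and $G=\operatorname{hull}(A(w))$. This is a solid, and $\partial G\subset\partial A(w)$. Let $S$ consist of $\partial G$ and of shortest paths from $w_1$ and $w_L$ to $\partial G$. Then $(w,S)$ is a framed forest, and its set $E=E(w)$ satisfies $|\partial G|\le2\operatorname{Per}(E)$. The two paths have length at most $C|G|^{1/3}\le C\operatorname{Per}(E)$. Proposition 2.1 therefore yields
$$\sum_{w\in\Omega_L}W(w)\,e^{(\beta-C\sqrt\beta)\operatorname{Per}(E(w))}\le2.\tag{4.4}$$

Since $|E|\ge L$, (4.4) and (3.1) bound $\tilde Z_L$ from above. Proposition 2.2 with $k=0$ bounds it from below. For large $L$ we get
$$\big|\log\tilde Z_L+\tau\beta L^{2/3}\big|\le C\sqrt\beta\,L^{2/3}.\tag{4.5}$$
This is the estimate of Theorem B(i), with $F(\beta)=5\beta+f$.

Cutting the walk at $h=\lfloor L/2\rfloor$ gives
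$$P_{L,\beta}(N_L<L^{2/3})\le12\,e^{\beta L^{2/3}}\,\tilde Z_h\tilde Z_{L-h}/\tilde Z_L .$$
By (4.5) this tends to $0$, because $\tau(2^{1/3}-1)>1.9$. Theorem B(i) is proved.

From (4.4) and (4.5) we also obtain
$$P_{L,\beta}\Big(\operatorname{Per}(E)>(\tau+C\beta^{-1/2})L^{2/3}\Big)\le e^{-L^{2/3}}.\tag{4.6}$$
Outside this event, (3.1) shows that $|E\setminus A(w)|\le C\beta^{-1/2}L$. For $\beta$ large, (3.2) applies to $E$, and (1.2) follows. $\square$

### 4.4. Isolating a thin part, i.e., proof of Proposition 2.3

Fix a small $\theta\in(0,1/4)$ depending on $\eta$. By Lemma 3.1(b) there is $t_0=C\sqrt M\,\ell$ such that $|\partial G|\le t_0^2$ and $|G|\le t_0^3$.

We let a finite family of cubes evolve, starting from the two cubes of radius $t_0$ centred at $v$ and $v'$. Whenever two cubes of radii $r,r'$ are at sup-distance at most $1$, we replace them by a cube of radius at most $r+r'+1$ containing both. The current boxes are denoted by $\Delta_i$, their radii by $r_i$ and their union by $\mathcal K$.

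The *depth* of a site is its sup-distance to the complement, in $\mathbb R^3$, of the union of the cubes. It never decreases, and the sites of $\partial\Delta_i$ have depth less than $1$.

The evolution proceeds in rounds $j=0,1,\dots$. In round $j$ we put
$$t=2^{-j}t_0,\qquad\lambda=\frac{C_3\ell}{(\theta t)^2},$$
where $C_3=C_3(\theta,M)\ge1$ is fixed in Step 3. The round is performed only if $\lambda\le1$. At its start, every box meets $\partial G$ and
$$|\partial G\setminus\mathcal K|\le t^2,\qquad|G\setminus\mathcal K|\le t^3.\tag{4.7}$$
This holds for $j=0$, because the initial boxes meet $G$ and have more than $t_0^3$ sites.

**Step 1: covering the thick parts.** Tile the lattice by cubic cells of side $\lceil\theta t\rceil$. Call a cell *heavy* if at least half of its sites belong to $G\setminus\mathcal K$. There are at most $2\theta^{-3}$ heavy cells.

Increase all radii by $t$. For each heavy cell, add a cube of radius $t$ centred at one of its sites in $G\setminus\mathcal K$. By (4.7), a new cube meets $\partial G$ or an old cube. So after merging, every box still meets $\partial G$.

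All sites of heavy cells, and of cells meeting the old set $\mathcal K$, now have depth at least $1$. In the remaining cells Lemma 3.1(b) applies to $G$. Hence the set $G'$ of sites of $G$ with depth less than $1$ satisfies
$$|G'|\le C\theta t^3,\qquad|G'\cap\partial G|\le t^2.\tag{4.8}$$

**Step 2: choosing the cut.** Let each cube grow about its centre at speed $\dot r_i=t+\lambda r_i$ during one unit of time, merging as above. The depth of a site of $\Delta_i$ grows at the same speed. Therefore, for every $y\in G$,
$$\int_0^1\sum_i(t+\lambda r_i)\,\mathbf 1_{\{y\in\partial\Delta_i\}}\,du\le\mathbf 1_{\{y\in G'\}}.$$
Put $p_i=|\partial G\cap\partial\Delta_i|$. By (4.8) there is a time at which
$$\sum_i|G\cap\partial\Delta_i|\le C\theta t^2,\qquad\sum_ir_ip_i\le3t^2/\lambda.\tag{4.9}$$
The round ends at that time.

**Step 3: the total radius.** At most $C\theta^{-3}(j+1)$ cubes have been created by the end of round $j$. If $\rho_j$ is the sum of the radii at the start of that round, then
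$$\rho_{j+1}\le e^{\lambda}\big(\rho_j+C\theta^{-3}(j+1)2^{-j}t_0\big).$$
The values of $\lambda$ in the rounds performed sum to at most $4/3$, whatever $C_3$ is. So the total radius never exceeds $C\theta^{-3}t_0$, and we define $C_3\ell$ to be this bound.

**Step 4: conclusion.** Suppose that at the end of a round $p=|\partial G\setminus\mathcal K|>t^2/4$. The connected set $\partial G$ meets both $\Delta_i$ and its complement, so it meets $\partial\Delta_i$. Every component of $G\cap\partial\Delta_i$ then contains a site of $\partial G$, since a component containing none would be the whole of the connected set $\partial\Delta_i$.

Let $S_i$ be the union of $G\cap\partial\Delta_i$, of a connected set through these $p_i$ sites given by Lemma 3.1(d), and of paths joining it to $\{v,v'\}\cap\Delta_i$. By (4.9) and the Cauchy–Schwarz inequality,
$$\sum_i|S_i|\le C\theta t^2+C\sum_ir_i(\sqrt{p_i}+1)\le C\theta t^2+C\sqrt{C_3\ell\,t^2/\lambda}+CC_3\ell\le C\theta t^2.$$
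Moreover $|G\setminus\mathcal K|\le C\theta t^3$ by (4.8), and $t^2/4\ge\ell$ since $\lambda\le1$. Thus (2.1) holds if $\theta$ is small. There have been $O(\log\ell)$ rounds, hence there are $O(\log\ell)$ boxes.

If instead $p\le t^2/4$, then (4.7) holds with $t/2$ in place of $t$, and we continue. Suppose that this happens until $\lambda>1$. Then $|\partial G\setminus\mathcal K|\le C_3\ell/\theta^2$. Since $\partial G$ is connected,
$$\operatorname{diam}G=\operatorname{diam}\partial G\le CC_3\ell/\theta^2.$$
This is excluded by taking $C_2$ large. $\square$

### 4.5. The diameter, i.e., proof of (1.1)

Let $\ell=L^{1/3}$ and $M=4\tau$, and let $\eta$ be a small absolute constant. Take for $C_0$ the constant $C_2$ of Proposition 2.3. By (4.6), the set $G=\operatorname{hull}(A(w))$ satisfies $|\partial G|\le M\ell^2$, except with probability $e^{-\ell^2}$. Consider a walk with this property and with diameter larger than $C_0\ell$. Apply Proposition 2.3 with $\{v,v'\}=\{w_1,w_L\}$.

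**Step 1: cutting the walk.** The edges of $w$ in $\Delta_i$ form a forest with ends in $S_i$. The surgery along $S_i$, performed on this forest alone, turns it into a polygon $\gamma_i$ with $m_i$ sites.

Let $\omega_0$ be the set of edges of $w$ having an extremity outside $\mathcal K$, and let
$$S_0=(\partial G\setminus\mathcal K)\cup\bigcup_iS_i .$$
The pair $(\omega_0,S_0)$ is a framed forest, for three reasons.

- The ends of $\omega_0$ lie in $\bigcup_iS_i$.
- The set $S_0$ is connected. Indeed $\partial G$ is connected, meets every box, and can enter or leave $\Delta_i$ only through $S_i$.
- A path from $G\setminus\mathcal K$ to infinity meets $\partial G\setminus\mathcal K$ or some $G\cap\partial\Delta_i$. So $A(\omega_0)\subset\operatorname{hull}(S_0)$.

Furthermore $\partial G\setminus\mathcal K\subset\partial A(\omega_0)$. The set $E$ of this framed forest thus has $\operatorname{Per}(E)\ge p/2$, while $|S_0\setminus\partial A(\omega_0)|\le\eta p$. By Proposition 2.1, the framed forests arising with a given $p$ have total weight at most $e^{-\beta p/3}$.

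**Step 2: comparing the weights.** The cuts and the surgeries involve at most $C\eta p$ sites, so
$$W(w)\le e^{C\beta\eta p}\,W(\omega_0)\prod_iW(\gamma_i).$$
The translation classes of $(\omega_0,S_0),\gamma_1,\dots,\gamma_k$ come from at most $e^{C\eta p}L^{Ck}$ walks. Indeed, it suffices to specify the connected sets $S_i\subset S_0$ with their roots, the position of each $\gamma_i$ relative to $S_i$, the modified edges and the orientation of $w$.

**Step 3: reassembling.** Put $m=L-\sum_im_i$. It differs from $|A(w)\setminus\mathcal K|$ by at most $C\eta p$, and
$$p\le|A(w)\setminus\mathcal K|\le|G\setminus\mathcal K|.$$
Hence $m\ge p/2\ge C_1k$ and $m^{2/3}\le2\eta p$. Proposition 2.2 gives
$$\prod_iq_{m_i}\le\tilde Z_L\,e^{C\beta\eta p+C_\beta\log^2L}.$$
There are at most $e^{O(\log^2L)}$ choices of $(k,m_1,\dots,m_k)$. The walks under consideration therefore have probability at most
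$$\sum_{p\ge\ell}\exp\big(-\beta p/3+C\beta\eta p+C_\beta\log^2L\big).$$
The constant $C$ does not depend on $\eta$. For $\eta$ small and $L$ large, the sum is at most $e^{-\beta\ell/5}$. This proves (1.1). $\square$

## 5. Proof of Theorem D

The proof has four steps. We define $f$ from dense configurations, prove the lower bound on $Q(X)$, deduce that holes are rare, and use this to prove the upper bound. We set $\delta=a/\beta$, where the absolute constant $a$ is fixed in Step 3, and we assume that $\delta\le1/2$. Until $a$ is fixed, the constants $C$ do not depend on it.

### Step 1: definition of $f$

Let $\Lambda_N$ be a cube of $N^3$ sites. Let $\mathcal M_N$ be the class of random forests $\omega$ with edges in $\Lambda_N$, with ends in $\partial\Lambda_N$, and with $\mathbf E|A(\omega)|\ge(1-\delta)N^3$. Define
$$f=\limsup_{N\to\infty}\ \sup_{\omega\in\mathcal M_N}\frac{\operatorname{Ent}(\omega)-\beta\,\mathbf E\operatorname{Per}(A(\omega))}{\mathbf E|A(\omega)|}.$$
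Filling the cube with parallel lines shows that $f\ge0$. The bound $\operatorname{Ent}(\omega)\le6N^3\log2$ shows that $f\le9$. With $\Phi(\omega)=\operatorname{Ent}(\omega)+\mathbf E\log W(\omega)$, we have
$$\limsup_{N\to\infty}N^{-3}\sup_{\omega\in\mathcal M_N}\Phi(\omega)=0.\tag{5.1}$$
Below, $X$ and $\beta$ are fixed when $N\to\infty$.

### Step 2: the lower bound

Along a subsequence, choose $\omega\in\mathcal M_N$ with $\Phi(\omega)=o(N^3)$. Let $\omega_y$ be the set of edges of $\omega$ at $y$, and let
$$U_y=\mathbf 1_{\{y\in A(\omega)\}}\Big(f+\tfrac\beta2\,\#\{z\sim y:z\notin A(\omega)\}\Big).$$
Then $\sum_yU_y=-\log W(\omega)$. By Shearer's inequality,
$$\sum_{x\in\mathbb L}\Big[\operatorname{Ent}\big((\omega_y)_{y\in X+x}\big)-\mathbf E\sum_{y\in X+x}U_y\Big]\ge|X|\,\Phi(\omega).$$
The terms with $B_{30}(X)+x\not\subset\Lambda_N$ contribute $O(N^2)$. Let $V_x$ be the number of vacant sites in $B_{20}(\partial X)+x$. Over the other values of $x$, the average of $\mathbf EV_x$ is at most $C\delta|\partial X|$. So for large $N$ one of these values, which we take as the origin, satisfies
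$$\operatorname{Ent}\big((\omega_y)_{y\in X}\big)-\mathbf E\sum_{y\in X}U_y-6\beta\,\mathbf EV_0\ge-1-Ca|\partial X|.$$

Apply Lemma 3.3 with $S=B_{15}(\partial X)$ and with $s$ at distance $15$ from $X$, and keep the edges in $X$. We get a forest $\omega'\in\mathcal F(X)$ whose set of holes $D$ consists of the vacant sites of $\omega$ in $X\setminus B_{20}(\partial X)$. It satisfies
$$\operatorname{Ent}(\omega')\ge\operatorname{Ent}\big((\omega_y)_{y\in X}\big)-C|\partial X|$$
and
$$f|X\setminus D|+\beta\operatorname{Per}(D)\le\sum_{y\in X}U_y+6\beta V_0+C|\partial X|.$$
The Gibbs inequality now gives
$$\log Q(X)\ge-C(1+a)|\partial X|.\tag{5.2}$$

### Step 3: holes are rare

Filling $X$ with parallel lines gives $Q(X)\ge e^{-f|X|}$. The entropy of $\mathbf P_X$ is at most $C|X|$, so
$$\mathbf E_X\operatorname{Per}(D)\le C|X|/\beta .$$
Let $R_1\ge R$ be a large absolute constant. The holes $x$ with $B_{R_1}(x)\not\subset D$ number at most $C\operatorname{Per}(D)$. The other holes are handled by the next claim.

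**Claim 5.1.** *If $\beta$ is large enough in terms of $a$, then $\mathbf P_X(B_{R_1}(x)\subset D)\le1/\beta$ for every $x$.*

*Proof.* Put two holes in the same class if they are joined by a chain of holes with consecutive distances at most $12$. Fix a possible class $\mathcal D\supset B_{R_1}(x)$, and let $k=|\partial\mathcal D|$.

Every component $Y$ of $\mathcal D$ is a solid. Indeed, a finite component of $Y^c$ would lie in $X\setminus\partial X$ and contain occupied sites, with no edge of the forest leaving it. It would then contain a cycle.

Let $S$ be the union of $B_6(\partial\mathcal D)$ and of a shortest path from $x$ to $\partial\mathcal D$. This path has length at most $C\sqrt k$. The set $S$ is connected, has at most $Ck$ sites, and contains all edges leaving $\mathcal D$. By Lemma 3.1(c), there are at most $C^k$ possible classes for a given $k$.

Take $\omega\in\mathcal F(X)$ having $\mathcal D$ as a class, and take $\xi_Y\in\mathcal F(Y)$ for every component $Y$ of $\mathcal D$. We modify $\omega$ as follows.

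1. Link its paths into one cycle by virtual edges between their ends, which lie on $\partial X$.
2. Delete an edge at an occupied neighbour of $\mathcal D$, and add the forests $\xi_Y$.
3. Perform the surgery along $S$ with root $x$. It acts within $B_{12}(\mathcal D)$, which avoids $\partial X$ and all other holes.
4. Remove the virtual edges.

The result belongs to $\mathcal F(X)$. Its set of holes is contained in $D(\omega)$, and it differs from
$$(D(\omega)\setminus\mathcal D)\cup\bigcup_YD(\xi_Y)$$
by at most $C\sqrt k$ sites, situated near the shortest path. The map is at most $C^k$-to-one. Hence
$$\mathbf P_X(\mathcal D\text{ is a class})\prod_YQ(Y)\le C^k\,e^{-\beta\operatorname{Per}(\mathcal D)+C\beta\sqrt k}.$$
We have $\operatorname{Per}(\mathcal D)\ge k/2$ and $k\ge cR_1^2$. Choose $R_1$ so that $C\sqrt k\le k/4$. By (5.2), the probability in the claim is at most
$$\sum_{k\ge1}e^{C(1+a)k-\beta k/4},$$
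which is less than $1/\beta$ for large $\beta$. $\square$

Thus $\mathbf E_X|D|\le C_4|X|/\beta$, with $C_4$ independent of $a$. We now fix $a=2C_4$, so that
$$\mathbf E_X|D|\le\delta|X|/2.\tag{5.3}$$

### Step 4: the upper bound

We cover $\Lambda_N$ by overlapping copies of $X$ and compare the result with (5.1).

Order uniformly at random the translates $X+x$ that meet $\Lambda_N$. Give each of them an independent forest $\xi_x$ of law $\mathbf P_X$. The *leaf* of $y\in\Lambda_N$ is the first translate $X+x(y)$ containing $y$. The position $\pi(y)=y-x(y)$ is uniform on $X$. We call $y$ a hole if $\pi(y)\in D(\xi_{x(y)})$.

Let $\omega_0$ consist of the edges whose two extremities have the same leaf $X+x$ and which belong to $\xi_x+x$. This is a forest. Define the *seam*
$$\Sigma=\{y\in\Lambda_N:\pi(y)\in\partial X\}\cup\partial\Lambda_N.$$
If two neighbours have different leaves, the one with the earlier leaf belongs to $\Sigma$. So a site outside $B_1(\Sigma)$ has the same leaf as all its neighbours, and it has degree $0$ or $2$. With $\alpha=|\partial X|/|X|$, we have $\mathbf E|\Sigma|=\alpha N^3+O(N^2)$.

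**Claim 5.2.** *(a) The expected number of holes in $B_5(\Sigma)$ is at most $C\alpha\delta N^3+O(N^2)$.*

*(b) The expected number of components of $\Sigma$ is at most $1+N^3/|X|$.*

*Proof.* (a) Let $y$ be a hole within distance $5$ of $\Sigma\setminus\partial\Lambda_N$. The leaf of $y$ contains $B_{20}(y)$. So some earlier translate must meet $B_5(y)$ without containing $y$. There are at most $C|\partial X|$ such translates. The probability that one of them precedes all the $|X|$ translates containing $y$ is at most $C\alpha$. By symmetry this event is independent of $\pi(y)$, and (5.3) gives (a).

(b) In a component of $\Sigma$ not containing $\partial\Lambda_N$, take a site $y$ whose leaf $X+x$ is earliest. Let $z\in\partial X+x$ be a neighbour of $y$. If $z$ had an earlier leaf, it would belong to $\Sigma$, contradicting the choice of $y$. So its leaf is $X+x$, and $z\in\Sigma$.

Since $\partial X$ is connected, the component contains all of $\partial X+x$, with this same leaf. In particular it contains a site whose position is a prescribed element of $\partial X$. The expected number of such sites is $N^3/|X|$. $\square$

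By Lemma 3.1(d) and Jensen's inequality, there is a connected set $S\supset\Sigma$, depending only on the order, with
$$\mathbf E|S\setminus\Sigma|\le CN^3|X|^{-2/3}+O(N^2).$$
Extend $S$ by a segment to a site $s$ at distance $5$ from $\Lambda_N$. Apply Lemma 3.3 to $\omega_0$, and keep the edges in $\Lambda_N$. We obtain a forest $\omega$ with ends in $\partial\Lambda_N$. Its vacant sites in $\Lambda_N\setminus\partial\Lambda_N$ are exactly the holes outside $B_5(S)$. By (5.3), $\omega\in\mathcal M_N$ for large $N$.

Given the order, $\omega$ determines the edges of $\xi_{x(y)}$ at $\pi(y)$, for all $y\in\Lambda_N$, up to $C^{|S|}$ possibilities. Each element of $X$ is the position of $N^3/|X|$ sites on average. Shearer's inequality therefore gives
$$\operatorname{Ent}(\omega)\ge\frac{N^3}{|X|}\operatorname{Ent}(\mathbf P_X)-C\,\mathbf E|S|.$$
Let $V$ be the number of holes in $B_5(S)$. Counting the boundary edges from their vacant extremities gives
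$$-\mathbf E\log W(\omega)\le\frac{N^3}{|X|}\,\mathbf E_X\big[f|X\setminus D|+\beta\operatorname{Per}(D)\big]+(f+6\beta)\,\mathbf EV+O(N^2).$$
By Claim 5.2(a), $\mathbf EV\le C(\alpha\delta+|X|^{-2/3})N^3+O(N^2)$. Since $\beta\delta=a$, we arrive at
$$\Phi(\omega)\ge\frac{N^3}{|X|}\Big(\log Q(X)-C|\partial X|-C\beta|X|^{1/3}\Big)-O(N^2).$$
Together with (5.1) and Lemma 3.1(b), this yields
$$\log Q(X)\le C|\partial X|+C\beta|\partial X|^{1/2}.$$
If $|\partial X|\ge\beta$, the right side is at most $C\sqrt\beta|\partial X|$. Otherwise we use the trivial bound
$$\log Q(X)\le C|X|\le C|\partial X|^{3/2}\le C\sqrt\beta\,|\partial X|.$$
With (5.2) and (5.3), this proves Theorem D. $\square$

## 6. Proof of Theorem B(ii)

Let $0\le\beta\le1$. A *bridge* is a walk along which $y_1$ is minimal at the first site and maximal at the last. A single site counts as a bridge. Let $b_n$ be the total weight of the bridges in $\Omega_n$.

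Joining two bridges by the step $(1,0,0)$ gives $b_{n+m}\ge b_nb_m$. In this section we choose $f$ so that $b_n^{1/n}\to1$. Then $b_n\le1$ and $|f|\le C$.

For a large integer constant $C_5$, put
$$\bar b_n=\max\{b_m:n/2\le m\le C_5n\},$$
so that $\bar b_n\bar b_m\le\bar b_{n+m}\le1$. For a walk $w$ avoiding a set $O$, let $e(w,O)$ be the number of edges between $A(w)$ and $O$.

**Lemma 6.1.** *There is an absolute constant $\kappa\in(0,1)$ such that, for every $n$ and every $O$,*
$$\sum_{w}W(w)\,e^{\kappa e(w,O)}\le Cn\,\bar b_n,$$
*the sum running over the bridges of $\Omega_n$ that avoid $O$.*

*Proof.* Let $R'=2R+1$, and let $M$ be a large constant. For each $w$, choose a maximal set $J(w)$ of sites of $O$ that are adjacent to $w$ and lie at distance more than $M$ from each other and from the ends of $w$. Then
$$e(w,O)\le C(|J(w)|+2),\qquad|J(w)|\le n/(M-2).$$

For $o\in J(w)$, we can force the walk through $o$. Join its ends by a virtual edge, and delete an edge at a neighbour of $o$. Perform the surgery along the union of $B_2(o)$ and of a segment from $o$ to a root at distance $R+1$. Then remove the virtual edge. Only edges in $B_{R'}(o)$ have changed.

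Doing this at every site of a subset $I\subset J(w)$ gives a walk $w^I$ with the same ends, such that $W(w^I)\ge c^{|I|}W(w)$. If $M$ is large, $w^I$ has between $n/2$ and $2n$ sites. The set $A(w^I)\cap O$ contains $I$ and is contained in $B_{R'}(I)$. So $w^I$ determines $|I|$, and it has at most $C^{|I|}$ preimages $(w,I)$. Summing over $I$, we get
$$\sum_wW(w)(1+c)^{|J(w)|}\le\sum_{w'}W(w').$$
Here $w'$ runs over the walks from $0$ with between $n/2$ and $2n$ sites that stay in the slab $-R'\le y_1\le T+R'$, where $T\ge0$ is the last value of $y_1$.

Given such a $w'$, place a segment of large constant length on each side of the slab, parallel to the first axis and in line with the corresponding end. Connect the segments to $w'$ by surgeries of bounded size: one if the two ends are close to each other, and two otherwise. In each surgery, the two ends to be preserved are joined by a virtual edge.

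The result is a bridge with between $n/2$ and $C_5n$ sites and with weight at least $cW(w')$. It has at most $C$ preimages. Hence the last sum is at most $Cn\bar b_n$. $\square$

Let $\beta\le\beta_1=\kappa/2$, and define
$$Y_n=\sup_O\sum_{w\in\Omega_n\text{ avoiding }O}W(w)\,e^{\kappa e(w,O)}.$$
Suppose that $w$ is split into consecutive disjoint pieces $w^1,\dots,w^k$, and let $O_i$ be the union of $O$ and of the pieces before $w^i$. Since $\beta\le\kappa$,
$$W(w)\,e^{\kappa e(w,O)}\le\prod_iW(w^i)\,e^{\kappa e(w^i,O_i)}.\tag{6.1}$$

We use the following splitting. Start at the first minimum of $y_1$. Cut just after the last maximum of the remaining walk, then just after the last minimum of what remains, and so on. Treat the part before the first minimum in the same way, read backwards. The pieces are bridges or images of bridges under $y\mapsto-y$. On each side their spans strictly decrease, so there are at most $3\sqrt n$ pieces.

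Summing (6.1) over the pieces, from the last to the first, Lemma 6.1 gives
$$Y_n\le e^{C\sqrt n\log(2n)}\,\bar b_n.\tag{6.2}$$
In particular $\tilde Z_L\le Y_L\le e^{C\sqrt L\log L}$.

Next apply (6.1) to pieces of $n$ sites. This gives $b_{kn}\le\tilde Z_{kn}\le(12Y_n)^k$ for every $k$, so $Y_n\ge1/12$. By (6.2) with $n=\lfloor L/C_5\rfloor$, every large $L$ admits $m\in[cL,L]$ with $b_m\ge e^{-C\sqrt L\log L}$. Repeat this with $L-m$, and so on. The remainders decrease geometrically, so
$$\tilde Z_L\ge b_L\ge e^{-C\sqrt L\log L}.$$
This proves the estimate on $Z_{L,\beta}$, with $F(\beta)=5\beta+f$.

Finally, cutting the walk at $h=\lfloor L/2\rfloor$ gives
$$E_{L,\beta}\big[e^{\kappa N_L/2}\big]\le12\,Y_hY_{L-h}/\tilde Z_L\le e^{C\sqrt L\log L}.$$
Markov's inequality completes the proof. $\square$
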